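\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbf C}\newcommand{\RR}{\mathbf R}\newcommand{\KK}{\mathbf K}
\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}\newcommand{\cV}{\mathcal V}
\newcommand{\Db}{\mathfrak{Db}}
\DeclareMathOperator{\coker}{Coker}\DeclareMathOperator{\reel}{Re}
\DeclareMathOperator{\diag}{diag}
\let\wt\widetilde\let\wh\widehat\let\eps\varepsilon

\begin{document}
\title{Hermitian duality for coherent $\cD$-modules}
\author{Claude}
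\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, on a complex manifold, Gevrey ultradistributions of any order form a stalkwise injective module over the ring of holomorphic differential operators. With these coefficients, Kashiwara's Hermitian duality functor is therefore exact on all coherent $\cD$-modules, and every compatible holomorphic linear system is locally solvable.
\end{abstract}
\maketitle

\section*{Introduction}
Hermitian duality rests on the exactness of the functor $\mathcal Hom_{\cD_X}(\,\cdot\,,\Db_X)$, where $\Db_X$ is the sheaf of distributions on a complex manifold $X$. M.~Kashiwara \cite{Kas} proved this exactness for regular holonomic modules, and C.~Sabbah \cite{Sab99} used it to compare Hermitian duality with vanishing cycles. Its extension to holonomic modules, still conjectural in \cite{Sab99}, is now a theorem \cite{Moc,Sab13}.

In this paper we remove holonomicity altogether, replacing distributions with ultradistributions of an arbitrarily large Gevrey order. The result is an analogue, for variable holomorphic coefficients, of the solvability theorem of Ehrenpreis, Malgrange and Palamodov. Nothing is assumed on the characteristic variety, the multiplicities or the lower order terms. We do not obtain the statement for $\Db_X$ itself.

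\section{Hermitian duality with Gevrey coefficients}
\subsection{The main theorem}
Let $X$ be a complex manifold of dimension $n$ and fix $s\in{}]1,\infty[$. Denote by $\Db_X^*$ the sheaf of ultradistributions of Gevrey order $s$ on the underlying real manifold, of either Beurling or Roumieu type \cite{Kom}. It is a left module over $\cD_X$ and $\cD_{\overline X}$, and it contains $\Db_X$.

\begin{theorem}\label{th:main}
For any coherent $\cD_X$-module $\cM$ and any $j>0$, we have
\[
\mathcal Ext^j_{\cD_X}(\cM,\Db_X^*)=0.
\]
Equivalently, $\Db^*_{X,x}$ is an injective $\cD_{X,x}$-module for any $x\in X$.
\end{theorem}

\begin{corollary}
\begin{enumerate}
\item The functor $\mathcal Hom_{\cD_X}(\,\cdot\,,\Db_X^*)$, from coherent $\cD_X$-modules to $\cD_{\overline X}$-modules, is exact.
\item Let $P$ be a matrix with entries in $\cD_{X,x}$, and let $f$ be a column of germs in $\Db^*_{X,x}$, for instance of distributions. Then $Pu=f$ has a solution with entries in $\Db^*_{X,x}$ if and only if $Qf=0$ for every row $Q$ over $\cD_{X,x}$ such that $QP=0$.\qed
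\end{enumerate}
\end{corollary}

\subsection{Relation with earlier results}
For distributions, the corresponding vanishing is known for systems of order zero \cite{Mal}, for constant coefficients \cite{Ehr,Pal}, and for holonomic modules. The last case \cite{Sab00,Moc,Sab13} relies on the resolution of turning points of Kedlaya and Mochizuki. A relative regular version is given in \cite{MFS}. The microlocal vanishing theorems of \cite{SKK,KKO,HS} require a characteristic variety of a special type, and that of \cite{Sch} concerns the highest degree.

Our proof uses no normal form for $\cM$. A failure of solvability is localized in a box of phase space. We choose such a box extremal among curved boxes, and show that one variable can then be eliminated. The curved boxes are inspired by the work of Fefferman and Phong \cite{Fef}, and the weighted estimates by Sj\"ostrand's calculus \cite{Sjo}. Proposition~\ref{prop:wielandt} is a quantitative form of Wielandt's argument \cite{Wie}. The flatness proof in Lemma~\ref{lem:tate} imitates Kleiman's use of generic translates \cite{Kle}.

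\section{Boxes}
\subsection{Notation}
We work in an ultrapower of $\RR$, so that numbers, vectors and operators are internal objects, i.e.\ sequences modulo an ultrafilter. We write $a\ll b$ or $a=o(b)$ if $a/b$ is infinitesimal. Unspecified constants $c,C,N>0$ are standard. We freely use overspill: an internal set containing all standard integers contains all sufficiently small unlimited ones, and one containing all unlimited integers contains all large standard ones.

Fix an unlimited number $\Lambda$. A number is \emph{moderate} if its modulus is $\le\Lambda^N$ for some $N$, and \emph{tiny} if it is $\le\Lambda^{-N}$ for all $N$.

\subsection{Symbols}
A \emph{box} consists of numbers $\hbar_1,\dots,\hbar_n>0$ with moderate inverses and of a \emph{strength} $\mu\ge\Lambda^c$. Its coordinates $\xi=(q,p)$ are the operators $q_j=x_j$ and $p_j=\hbar_j\partial_{x_j}$ on $L^2(\CC^n)$. They are normal, and each $\xi_i$ commutes with each $\xi_j^*$. Put
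\[
\hbar=\max\hbar_j,\qquad h_j=\mu\hbar_j,\qquad h=\mu\hbar.
\]
Unless otherwise stated we assume $h\ll1$. A number is \emph{negligible} if it is $O(e^{-N\mu})$ for all $N$. The \emph{sub-box} with centre $z\in\CC^{2n}$, radii $\rho_j$ and strength $\nu\le\mu$ has coordinates $(\xi_j-z_j)/\rho_j$. We identify it with a box by the Stone--von Neumann theorem.

For a noncommutative series $a=\sum a_I\xi^I$ put $|a|_R=\sum|a_I|R^{|I|}$. Let $a_D$ be the operator obtained by deleting the words of length $>D$, written in normal order (the $p_j$ on the left). Counting contractions gives
\begin{equation}\label{eq:order}
|\text{normal form of a word of length }k|_R\le(R+\sqrt{k\hbar})^k.
\end{equation}
Take $\mu\ll D\ll1/\hbar$. Let $\cR$ be the set of series with $|a|_R$ moderate for some standard $R>4$, modulo those with $|a_D|_R$ negligible for some such $R$. Define $\wh\cR$ similarly, with the bound $e^{o(\mu)}$ instead of a moderate one. The radius $4$ may be replaced by any larger standard number.

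By \eqref{eq:order} these are rings, independent of $D$. For the same reason, a convergent substitution preserving the commutation relations induces a ring homomorphism. This applies to the restriction to a sub-box.

A \emph{complex on a box} is a complex $C_\ell\to\dots\to C_0$ of free right $\cR$-modules of finite rank, with series chosen to represent the entries of its differential $d$.

\subsection{Coherent states}
Choose widths $\sigma_j$ with $\sigma_{q_j}\sigma_{p_j}=\hbar_j$ and $\mu\sigma_j^2\ll1$. By default both widths of a pair are $\sqrt{\hbar_j}$. We take $D\ll\sigma_j^{-2}$ and put $|w|_\sigma^2=\sum|w_j|^2/\sigma_j^2$.

For $w\in\CC^{2n}$, let $e_w$ be the unit ground state of $\sum(\xi_j-w_j)^*(\xi_j-w_j)/\sigma_j^2$. Each $(\xi_j-w_j)/\sigma_j$ is a combination of a creation and an annihilation operator of this oscillator. It thus has norm $\le C\sqrt k$ on states with fewer than $k$ quanta. Put
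\[
\wt u(w)=\langle u,e_w\rangle,\qquad\chi_Eu=c_\hbar\int_E\wt u(w)e_w\,dw,
\]
where the moderate constant $c_\hbar$ is such that $\chi_{\CC^{2n}}=1$.

\begin{lemma}\label{lem:local}
\begin{enumerate}
\item For $|w|\le3$ we have $|\langle a_De_w,e_{w'}\rangle|\le C|a|_4\,e^{-c|w-w'|_\sigma^2}$, and likewise for $a_D^*$.
\item Let $f$ be a holomorphic quadratic polynomial with $\sigma_i\sigma_j|\partial_i\partial_jf|\ll1$, quantized symmetrically. The series $F=\exp(f(\xi)^*)$ converges on coherent states and their derivatives, commutes with the $\xi_j$, and
\[
|\langle Fe_w,e_{w'}\rangle|\le C\exp\Bigl(\reel f(w)+C\sum\sigma_j^2|\partial_jf(w)|^2-c|w-w'|_\sigma^2\Bigr).
\]
The same bound holds for $F^*$.
\item Let $\xi'$ be other box coordinates, with the same strength and with coherent states $e'$. Assume that $\xi$ and $\xi'$ are polynomials in each other, of standard degree and with limited coefficients. For limited $w,w'$, the number $\langle e_w,e'_{w'}\rangle$ is negligible unless $w'-\xi'(w)$ is infinitesimal.
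\end{enumerate}
\end{lemma}

\begin{proof}
For $k\le D$, normality gives
\[
\|(\xi_j-w_j)^ka_De_w\|=\|a_D(\xi_j-w_j)^{*k}e_w\|\le|a|_4(C\sigma_j\sqrt k)^k.
\]
Apply Chebyshev's inequality to the spectral measures of $\xi_j$ in the states $a_De_w$ and $e_{w'}$. This proves (1) if $|w-w'|_\sigma^2\le CD$. Beyond that range, use that $a_De_w$ has at most $D$ quanta. The same argument with $\xi'_j$ proves (3).

For (2), expand $f$ at $w$, and let $l$ be the size of its linear part in the variables $(\xi_j-w_j)/\sigma_j$. If $\mathsf N$ counts quanta, then
\[
e^{-\reel f(w)}\|2^{\mathsf N}Fe_w\|\le\sum_k(Cl\sqrt k+o(k))^k/k!\le Ce^{Cl^2},
\]
and the estimate follows.
\end{proof}

Hence elements of $\wh\cR$, cutoffs $\chi_E$ and changes of widths preserve a bound $|\wt u|\le e^{-\mu\phi}$, with $\phi$ standard and continuous, locally and up to a factor $e^{o(\mu)}$.

\subsection{Good boxes}
Fix the length $\ell$, and put $\gamma=64^{-\ell-1}$ and $\eta=\gamma/64$. A \emph{vector of degree $j$} is a column of $\operatorname{rk}C_j$ elements of $L^2(\CC^n)$.

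\begin{definition}\label{def:good}
Let $d$ act as $d_D\chi_{\{|w|\le2\}}$, with $D=\sqrt{\mu/\hbar}$. The box is \emph{good} for the complex if, for any vector $u$ of degree $\ge1$ with $\|u\|\le1$ and
\[
|\wt u|\le e^{-\mu|w|^2},\quad|\wt{du}|\le e^{-\mu}\qquad(|w|\le1),
\]
there is a vector $v$ with $\|v\|\le e^\mu$ and
\[
|\wt v|\le e^{\mu(\eta-|w|^2/2)},\quad|\wt u-\wt{dv}|\le e^{-\mu/32}\qquad(|w|\le1/2).
\]
Otherwise it is \emph{bad}.
\end{definition}

This condition is internal, and makes sense even if $h$ is not infinitesimal. After $u$ is replaced by $\chi_{\{|w|\le1\}}u$, its hypotheses hold on $|w|\le2$ up to $e^{o(\mu)}$. We will always make this cutoff. What lies outside $|w|\le2$ is then negligible, and bounds without a specified domain refer to this ball.

\section{Acyclic complexes}
\subsection{Tate algebras}
The quotient $\KK$ of the moderate complex numbers by the tiny ones is a complete, algebraically closed, nonarchimedean field with $|\Lambda|=e$ (Robinson's field, cf.\ \cite{LR}). Let $\cV$ be its valuation ring. We lift its residue field $\mathbf k$ to a subfield of $\cV$.

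A \emph{Tate algebra} $\cK$ consists of the series in ordered monomials in $\xi_1,\dots,\xi_m$ whose coefficients tend to $0$ in $\KK$, with relations $[\xi_i,\xi_j]=\omega_{ij}\in\KK$, $|\omega_{ij}|<1$. The Gauss norm is multiplicative, and the reduction of $\cK$ is $\mathbf k[\xi]$.

\begin{lemma}\label{lem:tate}
The algebra $\cK$ is a Noetherian domain, and submodules of $\cK^b$ are closed. If $\omega$ is nondegenerate, then $\cK$ is simple, and any contractive homomorphism $\varphi$ from $\cK$ to a Tate algebra $\cK_1$ is flat.
\end{lemma}

\begin{proof}
Let $|f|=1$. After a linear change of variables, the reduction of $f$ is monic in $\xi_m$, up to a constant. Euclidean division and iteration make $\cK/f\cK$ finite over the algebra in $m-1$ variables. So $\cK$ is Noetherian by induction. Closedness follows from the open mapping theorem as in \cite[3.7.2]{BGR}. In particular, exact complexes of finite free modules remain exact after $\wh\otimes\,c_0$.

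Let $\omega$ be nondegenerate. A two-sided ideal is stable under derivatives. Some derivative of $f$ has a nonzero constant reduction, so is a unit. Thus $\cK$ is simple.

Add central variables and map $\cK$ to $\cL=\cK_1\langle t_1,\dots,t_m\rangle$ by $\xi\mapsto\varphi(\xi)+t$. The ordered monomials in $\varphi(\xi)+t$ are unitriangular with respect to those in $t$. Hence $\cL\simeq\cK\wh\otimes\cK_1$ is flat over $\cK$.

Shrinking the radius of one $t_i$ to $|\eps|$ is a flat operation, because $t_i-\eps t'$ is injective on $M\langle t'\rangle$ for any finite $\cL$-module $M$. Indeed, the coefficients $m_k$ of an element of the kernel are $t_i$-torsion, so are killed by a fixed $t_i^N$, and $m_k=\eps^{-N}t_i^Nm_{k+N}=0$. Thus $\cK_1\langle t/\eps\rangle$ is flat over $\cK$.

For small $\eps$, conjugation by $\exp\bigl(\pm\sum t_i(\omega^{-1})_{ij}\varphi(\xi_j)\bigr)$ changes $\varphi(\xi)+t$ into $\varphi(\xi)$. For the latter structure $\cK_1$ is a direct summand.
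\end{proof}

\subsection{The local theorem}
For $|z|\le1$ and a small standard $\eps>0$, let $\cK_{z,\eps}$ be the Tate algebra in the variables $\Lambda^\eps(\xi-z)$. Expansion at $z$ defines a homomorphism $\cR\to\cK_{z,\eps}$. We call a complex on a box \emph{acyclic} if, for each $z$, the complex $C\otimes\cK_{z,\eps}$ is exact in positive degrees for all small enough standard $\eps$.

\begin{lemma}\label{lem:initial}
Let $\hbar_j=1/\Lambda$. Assume that the entries of $d$ are polynomials in $p,\hbar$ with standard coefficients holomorphic for $|q_j|<10$. If setting $\hbar=0$ gives a complex of analytic sheaves which is exact in positive degrees, then $C$ is acyclic.
\end{lemma}

\begin{proof}
Let $\cO$ be the analytic local ring at the standard part of $z$. Taylor expansion at $z$ gives $\cO\to\mathbf k[\![t]\!]$. Let $\mathfrak p$ be the preimage of $(t)$. By the Jacobian criterion, regular parameters of $\cO_{\mathfrak p}$ map to series with independent linear parts. The local criterion then shows that the map is flat.

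So the expansion of $C$ over the noncommutative ring $\cV[\![t]\!]$, $t=\xi-z$, reduces to a resolution over $\mathbf k[\![t]\!]$. After adding trivial complexes and changing bases, we may assume that this is a filtered resolution for the $t$-adic filtration, with suitable shifts. The changes of bases lift to $\cV[\![t]\!]$. Then $d$ is the sum of a homogeneous resolution $d^\circ$ over $\mathbf k[t]$, of higher terms with coefficients in $\cV$, and of finitely many other terms with coefficients of absolute value $<1$.

For small $\eps$ and the shifted norms on $C\otimes\cK_{z,\eps}$, the map $d$ differs from commutative multiplication by $d^\circ$ by a map of norm $<1$. A homogeneous $\mathbf k$-linear homotopy $H$ for $d^\circ$ has norm $\le1$. So $dH+Hd$ is invertible in positive degrees.
\end{proof}

\begin{theorem}\label{th:box}
A box with $h\ll1$ is good for any acyclic complex.
\end{theorem}

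We prove this in \S\ref{sec:proof}, and deduce Theorem~\ref{th:main} in \S\ref{sec:end}.

\section{Gluing good boxes}
In this section the complex is arbitrary.

\subsection{Covers and weights}
A \emph{cover} consists of a strength $\nu\in[\Lambda^c,\mu]$, a number $G\ge1$ and infinitesimal radii $\rho_j(z)$, for $|z|\le2$. Put $|w|_z^2=\sum|w_j|^2/\rho_j(z)^2$ and $B_z(r)=\{|w-z|_z\le r\}$. We require
\begin{equation}\label{eq:cover}
G\sqrt\nu\,\sigma_j\ll\rho_j(z),\qquad\rho_j(w)/\rho_j(z)=1+o(1)\ \text{ on }B_z(r)\text{ for limited }r.
\end{equation}
The point $z$ is \emph{good} if the sub-boxes with centre $z$, radii $4^{-k}\rho_j(z)$ and strength $\nu_k=64^{-k}\nu$ are good for $0\le k\le\ell$.

A \emph{weight} is a real function $\Phi=O(\mu)$ with $\sigma_j|\partial_j\Phi|\ll\sqrt\nu$ such that, at each $z$ and for the norm $|\cdot|_z$,
\[
\text{Levi form}\ge\nu,\qquad|\Phi''|\le CG\nu,\qquad|\Phi'''|\ll\nu.
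\]
A function $b=O(\mu)$ is \emph{slow} if it varies by $o(\nu)$ on each $B_z(1)$. Then $\Phi-b$ varies by $o(\nu+|w-w'|_\sigma^2)$ between any two points $w,w'$. Hence $d$ and the cutoffs preserve the bound $e^{-\Phi+b}$ up to $e^{o(\nu)}$, and remain local for it.

Below, $u$ has positive degree, and the sets on which goodness is assumed lie in a standard compact subset of the open unit ball.

\begin{lemma}\label{lem:step}
Let $\Theta$ be a weight minus a slow function. Let $E$ be a set and put $E^+=\bigcup_{z\in E}B_z(2)$. Assume that the points of $E^+$ are good, that $|\wt u|\le e^{-\Theta}$, and that $|\wt{du}|\le e^{-\Theta-\nu}$ on $E^+$. Then there is $v$ with $|\wt v|\le e^{-\Theta+\gamma\nu}$ such that $e^\Theta|\wt u-\wt{dv}|$ is at most $e^{-\gamma\nu}$ on $E$, $e^{\gamma\nu/2}$ on $E^+$, and $1+e^{-\nu}$ elsewhere.
\end{lemma}

\begin{proof}
We omit factors $e^{o(\nu)}$. Let $f_z$ be the holomorphic quadratic polynomial whose real part is the pluriharmonic part of the $2$-jet of $\Phi-b(z)$ at $z$, where $\Theta=\Phi-b$. Put $[u]=|\wt u|e^{\reel f_z}$. For good $z$ and $k\le\ell$, we have the following statement.
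\begin{quote}
$(*_k)$ If $[y]\le e^{-4^{-k}\nu|w-z|_z^2}$ and $[dy]\le e^{-\nu_k}$ on $B_z(4^{-k})$, there is $y'$ with $[y']\le e^{\eta\nu_k-4^{-k-1}\nu|w-z|_z^2}$ and $[y-dy']\le e^{-\nu_k/32}$ on $B_z(4^{-k-1})$.
\end{quote}
To see this, cut $y$ off to $B_z(4^{-k})$ and apply $F=\exp(f_z(\xi)^*)$, which commutes with $d$. By Lemma~\ref{lem:local} and \eqref{eq:cover}, the result satisfies the hypotheses of Definition~\ref{def:good} in the sub-box. Cut off its primitive and apply $F^{-1}$.

By \eqref{eq:cover} we may choose $\sqrt\nu\,\sigma_j/\rho_j\ll\tau\ll\tau'\ll\tau''\ll1/G$. Partition $\bigcup_{z\in E}B_z(1/2)$ into moderately many cells, each contained in some $B_z(\tau)$ with $z$ in the cell. Let $\chi_z$ be the corresponding cutoffs. Call a tuple $I=(z_0,\dots,z_k)$ of centres \emph{close} if $|z_i-z_j|_{z_i}\le\tau'$ for all $i,j$. The functions $\reel f_{z_i}$ then agree on $B_{z_0}(1)$ up to $o(\nu)$.

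Put $v_\emptyset=u$; it satisfies the hypotheses of $(*_0)$. For close $I$, define $v_I$ inductively by applying $(*_k)$ to $(\partial v)_I=\sum(-1)^iv_{I\smallsetminus z_i}$, after scalar normalization. This is possible because $\partial^2=0$ and $\nu_{k-1}/32\ge\nu_k$. The process stops as the complex has length $\ell$.

On $B_{z_0}(\tau'')$ we have $\Theta=\reel f_{z_0}+o(\nu)$. After cutting $v_I$ off to this ball, we get $|\wt v_I|\le e^{-\Theta+2\eta\nu}$ everywhere. On $B_{z_0}(\tau''/2)$, the transform of $dv_I-(\partial v)_I$ is at most $e^{-\Theta+(2\eta-2\gamma)\nu}$. Put $v_I=0$ if $I$ is not close, and
\[
A_k=\sum_I\chi_{z_0}[d,\chi_{z_1}]\cdots[d,\chi_{z_k}]v_I,\qquad
S_k=\sum_I[d,\chi_{z_0}]\cdots[d,\chi_{z_k}]v_I,\qquad S_{-1}=u.
\]
The operator products attached to tuples which are not close have weighted norm $O(e^{-N\nu})$ for all $N$. Near $E$ we have $\sum\chi_z=1$ to the same precision. Hence $dA_k=S_k+(-1)^kS_{k-1}$ on $E$, up to the errors above. A suitable sum $v=\sum\pm A_k$ telescopes and has the required properties.
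\end{proof}

\begin{lemma}\label{lem:slow}
Let $\Phi$ be a weight and let $b\ge0$ be slow. Assume that $|\wt u|\le e^{-\Phi+b}$. On $\{b>0\}$, assume that all points are good and that $|\wt{du}|\le e^{-\Phi-2\nu}$. Then there is $v$ with $|\wt v|\le e^{-\Phi+b+3\nu}$ and $|\wt u-\wt{dv}|\le e^{-\Phi+3\nu}$.
\end{lemma}

\begin{proof}
Put $g=\gamma\nu$. The function $b_t=\min(t,\max(b,2b-t+3g))$ is slow and at most $b+2g$, and $b_t\ge b$ for $t=\sup b$. Apply Lemma~\ref{lem:step} with $\Theta=\Phi-b_t$ and $E=\{b\ge t-3g\}$. We have $b_{t-g}\ge b_t-g$ on $E$, $b_{t-g}\ge b_t+g-o(\nu)$ on $E^+\smallsetminus E$, and $b_{t-g}\ge b_t$ elsewhere. So $t$ may be lowered by $g$, at the cost of a factor $1+e^{-\nu}$. Repeat this until $t\le2\nu$. The number of steps is moderate, and $du$ changes negligibly.
\end{proof}

\begin{proposition}\label{prop:flow}
Let $\Phi_0,\Phi_1$ be weights whose difference is $\mu$ times a standard smooth function. Assume that $|\wt u|\le e^{-\Phi_0+o(\mu)}$. On $\{\Phi_1\ge\Phi_0\}$, assume that all points are good and that $|\wt{du}|\le e^{-\Phi_1-c\mu}$. Then there is $v$ with
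\[
|\wt v|\le e^{-\min(\Phi_0,\Phi_1)+o(\mu)},\qquad|\wt u-\wt{dv}|\le e^{-\Phi_1+o(\mu)}.
\]
\end{proposition}

\begin{proof}
Choose an integer $m$ with $\mu\sup\rho_j\ll m\nu\ll\mu$. The function $b=\max(0,\Phi_1-\Phi_0)/m$ is slow. Pass linearly from $\Phi_0$ to $\Phi_1$ by $m$ applications of Lemma~\ref{lem:slow}. The total loss is $e^{3m\nu}$.
\end{proof}

In particular the box is good if all points of a cover with $|z|\le1/2$ are good and if, for some $\Psi=o(\mu)$, the functions
\begin{equation}\label{eq:weights}
\Phi_0=\mu|w|^2+\Psi,\qquad\Phi_1=\mu(|w|^2/2+1/16)+\Psi
\end{equation}
are weights.

\subsection{Three ways of shrinking a bad box}
\begin{corollary}\label{cor:zoom}
Let $\rho_j\ll1$ be constants, with $\Lambda^c\le\nu\ll\mu\min\rho_j^2$ and $h\ll(\nu/\mu)^2$. A bad box has a bad sub-box with centre $|z|\le1/2$, radii $4^{-k}\rho_j$ and strength $64^{-k}\nu$, for some $k\le\ell$.

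The sub-box may also be taken in other coordinates as in Lemma~\ref{lem:local}(3), in which the complex is defined, if the change of coordinates is affine up to $o(1)$ and maps the unit ball into $|w'|\le1/2$.
\end{corollary}

\begin{proof}
Take $\Psi=0$ and $G=\mu/\nu$. In the second case, transport \eqref{eq:weights} by the standard part of the change of coordinates.
\end{proof}

We call \emph{zoom} the case $\rho_j=\rho$, $\nu=\rho^3\mu$, $h\le\rho^7$. If successive zooms multiply the radius by $r$, they multiply $\mu$ by $r^3$ and $h$ by $r$.

Now let $J$ be a set of coordinates, and let $|a|\le3$, $r\ll1$, $\kappa\ll1$ and $L\ge\log(1/r)$. Put
\begin{gather*}
\delta(w)=(|w_J-a|^2+r^2)^{1/2},\qquad\Psi=\kappa\mu\,\delta^{2/L},\qquad\nu=\kappa\mu L^{-9},\qquad G=L^2,\\
\rho_j=\sqrt\kappa\,L^{-4}\quad(j\notin J),\qquad\rho_j=\min(L^{-3}\delta,\sqrt\kappa\,L^{-4})\quad(j\in J).
\end{gather*}
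The Levi form of $\Psi$ in $w_J$ is $\ge c\kappa\mu L^{-2}\delta^{-2}$, and its derivatives of order $k\ge1$ are $O(\kappa\mu L^{-1}\delta^{-k})$. So we get a cover for which the functions \eqref{eq:weights} are weights, provided that
\begin{equation}\label{eq:singular}
L^2\sqrt\nu\,\sigma_j\ll\rho_j,\qquad\sigma_j\mu\ll\sqrt\nu,\qquad\sigma_j\kappa\mu/r\ll\sqrt\nu\quad(\text{the last for }j\in J).
\end{equation}

\begin{corollary}\label{cor:dilate}
Let $J=\{p_1\}$ and $L=\log(1/r)$. Assume that $\max(h,h_1/r)\le L^{-N}$ for all $N$. A bad box has a bad sub-box of strength $\ge L^{-11}\mu$, with some centre $z$. Up to factors in $[L^{-5},L^{-3}]$, its radius is $\delta(z)$ for $p_1$ and $1$ for the other coordinates.
\end{corollary}

\begin{proof}
Take $\kappa=1/L$, $\sigma_{p_1}^2=\hbar_1r$ and $\sigma_{q_1}^2=\hbar_1/r$. Then \eqref{eq:singular} holds.
\end{proof}

Thus either $|z_{p_1}-a|\le r$, or the unit ball of the sub-box is at distance $\ge r/2$ from $\{p_1=a\}$. The loss of strength is only logarithmic in $r$.

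\begin{proposition}\label{prop:wielandt}
Let $J=\{q_1,p_1\}$ and $h_1=h$. A bad box has a bad sub-box of radii $\ge h$ and strength $\ge h\mu$, whose unit ball is at distance $\ge h$ from $\{w_J=a\}$. Here we assume $h\ge\Lambda^{-o(1)}$.
\end{proposition}

\begin{proof}
Take $L=\log(1/h)$, $r=h^{3/4}$, $\kappa=h^{2/3}$ and the default widths. Then \eqref{eq:singular} holds. Assume that all points of the unit ball with $\delta\ge6r$ are good. We show that the box is good.

Let $\Phi$ lie on the segment joining the weights \eqref{eq:weights}. Assume $|\wt u|\le e^{-\Phi}$ and $|\wt{du}|\le e^{-\mu+o(\mu)}$. The operators $Y=(q_1-a_1)^*/r$ and $Z=(p_1-a_2)^*/r$ commute with $d$, and $[Y,Z]=1/m$ with $m=h^{1/2}\mu$. For $k=\lfloor\mu/L^2\rfloor$ we have
\begin{equation}\label{eq:wielandt}
u=\frac{m^k}{k!}\sum_i(-1)^i\binom kiY^{k-i}Z^kY^iu,\qquad\frac{(2m)^k}{k!}\le e^{-(1/2-o(1))kL}.
\end{equation}

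Apply each word in blocks of at most $\nu$ letters. A block creates at most $\nu$ quanta, and $\nu\hbar\ll r^2$. So it multiplies a weighted bound by at most $(C\delta/r)^\nu$. Fix a standard smooth $\theta$ with values in $[0,1]$, equal to $0$ for $|w|\le0.9$ and to $1$ for $|w|\ge0.95$. After each block, use Lemma~\ref{lem:slow} to remove the slow function
\[
b=\nu\max\bigl(0,\ \log(\delta/6r)-\tfrac34L\theta\bigr).
\]
It vanishes unless $\delta\ge6r$ and $|w|\le0.95$, so the hypotheses of that lemma hold. Each block then lowers the weight by $\nu(C+\frac34L\theta)$. As $kL\ll\mu$, the resulting functions remain weights. The primitives produced along the way are multiplied by the remaining letters, which costs $e^{o(\mu)}$.

The words have length $2k$. By \eqref{eq:wielandt} we obtain $v$ with $|\wt v|\le e^{-\Phi+o(\mu)}$ and
\[
|\wt u-\wt{dv}|\le\exp\bigl(-\Phi+(\tfrac32\theta-\tfrac12+o(1))kL\bigr)\le\exp\bigl(-\Phi-\tfrac{4kL}\mu(\Phi_1-\Phi_0)\bigr).
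\]
The last inequality holds because $4(\Phi_1-\Phi_0)/\mu$ is $\le1/4$ everywhere and $\le-1.37$ for $|w|\ge0.9$. Iterating, we pass from $\Phi_0$ to $\Phi_1+o(\mu)$, so the box is good.
\end{proof}

\section{Proof of Theorem \ref{th:box}}\label{sec:proof}
We argue by induction on $n$. If $n=0$, lift a homotopy $H$ of $C\otimes\KK$. Then $dH+Hd$ is invertible over $\cR$ in positive degrees, and the assertion follows. Let $n\ge1$ and assume that the box is bad.

\subsubsection*{First step: finitely many scalar operators}
Zoom repeatedly down to a radius $\Lambda^{-c}$, with $c$ small, and let $z$ be the last centre. Choose $\eps<c/2$ such that $C$ becomes a resolution over $\cK=\cK_{z,\eps}$. Replace the box with the member $\cB$ of this chain having radius $\Lambda^{-2\eps+o(1)}$. Elements of $\cK$ lift to symbols on $\cB$, moderate for every standard radius. Identities in $\cK$ hold there up to tiny errors.

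Choose a maximal set of basis vectors of $C_0$ which are independent in $H_0(C\otimes\cK)$, and add to $C_1$ generators mapping onto them. The complex remains a resolution over $\cK$, and $\cB$ remains bad. The complex is now exact over the skew field of fractions of $\cK$.

Choose an invertible submatrix of maximal size in each differential. Let $H$ be the constant matrix sending its row basis vectors to its column basis vectors, and the other basis vectors to zero. The chain map
\[
\Delta=dH+Hd
\]
is invertible over the skew field, because $dH$ is so on boundaries. By the Ore condition, in each degree there are matrices $U,V,W$ over $\cK$ such that
\begin{equation}\label{eq:diag}
U\Delta,\qquad\Delta V,\qquad VW
\end{equation}
are diagonal with nonzero diagonal entries. We lift these matrices, and denote by $P_i$ lifts of all the diagonal entries.

\subsubsection*{Second step: an extremal box}
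An \emph{embedded box} is a box $\cB'$, for which $h'$ need not be infinitesimal, together with series $\wt\xi_j$ in its coordinates, such that
\begin{gather*}
\sqrt\mu\le\mu'\le\mu,\qquad\hbar'_j\ge\min_i\hbar_i,\qquad h'\le h_0,\\
|\wt\xi_j|_8\le8,\qquad\bigl|([\wt\xi_i,\wt\xi_j]-[\xi_i,\xi_j])_{D'}\bigr|_5\le e^{-D'/10}\quad\text{for }D'=\sqrt{\mu'/\hbar'}.
\end{gather*}
Substituting $\wt\xi$ for $\xi$ gives matrices $d$ and symbols $P_i$ on $\cB'$. By \eqref{eq:order}, the conditions on $\wt\xi$ persist under further changes of box coordinates of standard degree which shrink the box by an infinitesimal factor.

We fix small standard $h_0,\rho_0>0$ such that any bad embedded box with $\mu'\ge\mu^{3/4}$ has a bad embedded zoom with $\rho=\rho_0$. This is possible by overspill: the assertion is internal, and it holds for infinitesimal $\rho_0\ge1/\log\Lambda$ and $h_0=\rho_0^7$.

Let $\|P_i\|_{\cB'}$ be the supremum on the unit ball of $P_i(\wt\xi)_{\log^2\Lambda}$, viewed as a commutative polynomial. As $\cK$ is simple, there is an identity $1=\sum a_kP_ib_k$ up to a tiny error. Hence $\Lambda^{-N}\le\|P_i\|_{\cB'}\le\Lambda^N$, uniformly in $\cB'$. For a large standard $K$, choose a bad embedded box $\cB_0$ maximizing, up to a factor $2$, the quantity
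\begin{equation}\label{eq:potential}
\mu'^K\prod_j\hbar'_j\Big/\prod_i\|P_i\|_{\cB'}.
\end{equation}
Its strength satisfies $\mu_0\ge\mu\Lambda^{-C/K}\ge\mu^{7/8}$. Comparison with a bad zoom of $\cB_0$ shows that the standard part $P_i^\circ$ of $P_i/\|P_i\|_{\cB_0}$ is a nonzero holomorphic function on the open unit ball.

Group the pairs $(q_j,p_j)$ of $\cB_0$ into \emph{levels} of comparable $\hbar_j$, ordered by increasing $\hbar_j$. Each level carries a standard symplectic form, defined up to a constant. Call a pair \emph{active} if $\mu_0\hbar_j$ is not infinitesimal. The active pairs, if any, form the highest level.

Stratify the ball so that the following are constant on each stratum:
\begin{itemize}
\item the multiplicity $d_i$ of each $P_i^\circ$;
\item the rank of the projection to each initial segment of levels;
\item the rank of the active symplectic form on the fibres over the inactive variables.
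\end{itemize}

\subsubsection*{Third step: curved coordinates}
Let $l_1$ be a linear form in one level, whose pairs have been rescaled to have the same constant $\hbar_j$. Let $l_2$ be a linear form in the lower levels. With $g=\lambda l_1^al_2^b/\hbar_j$ and $\lambda\in\CC$, conjugation by the unitary operator $e^{g-g^*}$ gives the \emph{shear} $\xi\mapsto\xi+[g,\xi]$. Its standard part is a Hamiltonian transformation of that level, depending on the lower ones.

Products of shears realize any finite jet of a holomorphic family of symplectomorphisms of that level, parametrized by the lower levels. Indeed, shears give the translations and generate the linear symplectic group. One then proceeds degree by degree, since the functions $l_1^al_2^b$ span the polynomials.

A \emph{chart} is a finite composite of shears and diagonal affine maps, with limited coefficients and limited inverses. Consider a bad embedded sub-box of a chart, whose closed unit ball lies in the open unit ball of $\cB_0$, and whose radii and relative strength $\mu'/\mu_0$ are not infinitesimal. Its successive bad zooms converge to a standard point, which we call a \emph{bad point}.

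Choose a bad point lying in a stratum $S$ of largest possible dimension, and take it as the origin. The Darboux theorem with parameters gives coordinates in which one of the following holds.
\begin{enumerate}
\item[(a)] $S$ is open.
\item[(b)] $S\subset\{p_1=0\}$, and the first pair is inactive.
\item[(c)] $S\subset\{q_1=p_1=0\}$, and the first pair is active.
\item[(d)] $S=\{p_1=\dots=p_e=0\}$ with $e\ge1$, and these pairs are active.
\end{enumerate}
Case (b) occurs if $S$ does not submerse onto the inactive variables; one uses the first level at which submersivity fails. Otherwise, if $S$ is not open, we are in case (d) or (c), according to whether its fibres are coisotropic or not. In case (d), after a linear change, each $P_i^\circ$ lies in $(p_1,\dots,p_e)^{d_i}$ and contains the monomial $p_1^{d_i}$.

Fix a chart realizing these coordinates to a large standard order $m$. Stop the sequence of zooms at a radius $1/T$, where $T$ is unlimited. By overspill we may take $T$ so small that, for all $N$:
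\begin{itemize}
\item $T^N\le\log\Lambda$;
\item the ratios of constants in different levels, the inactive $\mu_0\hbar_j$, and the errors made in taking the standard parts above are $\le T^{-N}$;
\item near the origin, no bad embedded sub-box of this chart has its radii, its relative strength, and its distance to $S$ all $\ge T^{-N}$.
\end{itemize}
The last property holds with any standard bound in place of $T^{-N}$, by the choice of $S$. Corollary~\ref{cor:zoom}, with $\rho=1/\log T$, gives a bad box $\cB_1$ in this chart, within $C/T$ of the origin. It has radius $T^{-1+o(1)}$ and strength $T^{-3+o(1)}\mu_0$. Its active pairs have $h_j=T^{-1+o(1)}$.

All the exponents used below are independent of $m$. For large $m$, the last property therefore prevents the bad sub-boxes we construct from leaving the coordinate subspaces in (b), (c) and (d).

In case (a) the $P_i$ are invertible on $\cB_1$, and so is $\Delta$. The complex is then contractible and $\cB_1$ is good, a contradiction. Case (c) is excluded by Proposition~\ref{prop:wielandt}.

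In case (b), apply Corollary~\ref{cor:dilate} with $r=T^{-4K}$. The new box stays at $\{p_1=0\}$. Compared with $\cB_0$, the product $\prod\hbar_j$ has grown by at least $T^{4K}$. The strength is $T^{-3+o(1)}\mu_0$, and the $\|P_i\|$ have grown by at most a limited factor. This contradicts the maximality of \eqref{eq:potential}.

We are left with case (d). Put $\alpha=1/20$, $\bar d=1+\max d_i$, and fix a standard $\alpha'$ with $0<\alpha'<\alpha/\bar d$. Apply Corollary~\ref{cor:zoom} with radius $T^{-2\alpha}$ for $q_1$, radius $T^{-\alpha}$ for the other coordinates, and strength multiplied by $T^{-5\alpha}$. Up to $T^{o(1)}$, we then have $h_1=T^{-1-2\alpha}$ and $h_j=T^{-1-3\alpha}$ for $2\le j\le e$.

Apply Corollary~\ref{cor:dilate} to $p_1,\dots,p_e$ in turn, so as to raise $h_1,\dots,h_e$ to $T^{-\alpha'+o(1)}$. The radii of $p_2,\dots,p_e$ are now $T^{-\alpha+o(1)}$ times that of $p_1$. We obtain a bad box, whose coordinates and strength we again denote by $\xi$ and $\mu$, on which
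\[
P_i=c_i\bigl((p_1-a)^{d_i}+O(T^{-\alpha+o(1)})\bigr)
\]
for every limited radius. Here $c_i^{\pm1}$ is moderate and $|a|\le3$. Put $p=p_1-a$ and $q=q_1$. After scalar normalization of its columns, each matrix \eqref{eq:diag} has the form
\begin{equation}\label{eq:monic}
\mathbf P=\diag(p^{d_i})+E,\qquad|E|_R\le\theta^{\bar d},\qquad\theta\ll h_1\ll1.
\end{equation}

\subsubsection*{Fourth step: elimination of a pair}
We use symbols of radius $8$ in $p$ and the other coordinates. A prime denotes symbols independent of $p$, and a double prime symbols independent of $p$ and $q$.

On normal polynomials of degree $\le D$, left multiplication by a letter has norm $\le2R$ for $|\cdot|_R$. Hence multiplication by $E$ has norm $\le|E|_{2R}\ll1$. A Neumann series, truncated at degree $D$, gives unique division by $\mathbf P$ in $\cR$ and in $\wh\cR$. So $\mathbf P$ has an $\cR'$-linear left inverse, and $\coker\mathbf P$ is $\cR'$-free, with basis $(p/\theta)^k$, $k<d_i$, in the $i$th component.

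In this basis, right multiplication by $p$ is $A-\hbar_1\partial_q$ with $|A|\le C\theta$. The Picard series for $\hbar_1\partial_qY=AY$, $Y|_{q=0}=1$, gives
\[
|Y^{\pm1}|\le e^{C\theta/\hbar_1}=e^{o(\mu)}.
\]
Over $\wh\cR$, the module $\coker\mathbf P$ is therefore a direct sum of copies of $\wh\cR/p\wh\cR$. The endomorphism ring of the latter module is $\wh\cR''$.

Put $M_\bullet=C/\Delta C$. Since $U\Delta$ has an $\cR'$-linear left inverse, so has $\Delta$. Thus $M_j$ is a direct summand of $\coker(\Delta V)$ over $\cR'$, and is finite projective. Moreover it is the cokernel of
\begin{equation}\label{eq:present}
\Delta:\coker(VW)\longrightarrow\coker(\Delta V).
\end{equation}
Put $M^0_\bullet=M_\bullet/M_\bullet q$. It follows that $M_\bullet\otimes\wh\cR\simeq M_\bullet^0\otimes_{\cR''}\wh\cR/p\wh\cR$ as complexes. Taking projective resolutions, we get homotopy equivalences over $\wh\cR$
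\begin{equation}\label{eq:cone}
C\oplus C[1]\simeq\operatorname{Cone}(\Delta)\simeq\operatorname{Cone}\bigl(p:M^0_\bullet\otimes\wh\cR\to M^0_\bullet\otimes\wh\cR\bigr).
\end{equation}
The first one comes from $\Delta=dH+Hd$.

We claim that $M^0_\bullet\otimes\cK''_{z,\eps}$ is exact in degrees $\ge2$, for any $z$ and small $\eps$. Let $\cK'$ be obtained from $\cK''_{z,\eps}$ by adjoining $\Lambda^\eps q$. At $q=0$ and at the point $z$, each $P_i$ has $d_i$ infinitesimal zeros in $p$. For a small enough standard $\eps'$, all these zeros lie well inside discs of radius $\Lambda^{-\eps'}$, with mutual distances $\Lambda^{-o(1)}$. Let $\cK_b$ be the Tate algebras obtained from $\cK'$ by letting $p$ range over these discs.

Weierstrass division shows that the map
\[
\coker\mathbf P\otimes_{\cR'}\cK'\longrightarrow\bigoplus_b\coker\mathbf P\otimes_\cR\cK_b
\]
is between free $\cK'$-modules of the same rank. Its matrix differs by $O(\Lambda^{-\eps+N\eps'})$ from the constant Chinese remainder matrix, whose inverse is $O(\Lambda^{N\eps'})$. So it is bijective for small $\eps'$. By \eqref{eq:present}, the same holds for $M_\bullet$.

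By Lemma~\ref{lem:tate} the homomorphisms $\cK\to\cK_b$ are flat, so each $C\otimes\cK_b$ is a resolution. Hence $M_\bullet\otimes\cK'$ has homology only in degrees $0$ and $1$. This homology is finite over $\cK'$ and carries an action of $p$. Its $q$-torsion is killed by some $q^k$ and is stable under $p$, so it vanishes, because $[p,q^k]=k\hbar_1q^{k-1}$. Reduction modulo $q$ proves the claim.

Add contractible complexes to $M^0_\bullet$, and a projective module in degree $0$, to obtain a free complex $(C^0,d^0)$. By the claim, its part in degrees $\ge1$ is acyclic after a shift. By induction on $n$, Proposition~\ref{prop:flow} applies to it in degrees $\ge2$, with the weights \eqref{eq:weights} and $\Psi=0$.

\subsubsection*{Fifth step: conclusion}
By \eqref{eq:cone}, it is enough to find primitives in degrees $j\ge2$ for the cone of $p$ on $C^0$. We omit factors $e^{o(\mu)}$, and write $w=(w_1,w'')$ with $w_1\in\CC^2$.

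Give vectors in the first variable the norm $\|y\|_*^2=\int|\wt y|^2e^{\mu|w_1|^2}dw_1$. It is proportional to $\|e^{t\mathsf N}y\|^2$, with $t$ comparable to $h_1$. Conjugation by $e^{t\mathsf N}$ multiplies the creation part of $p_1$ by $e^t$ and its annihilation part by $e^{-t}$. Computing the commutator with the adjoint gives
\[
\|py\|_*^2\ge\hbar_1\sinh(2t)\,\|y\|_*^2.
\]
So $p$ has a left inverse $Q$ of moderate norm, with $\Pi=1-pQ$ an orthogonal projection. Both $Q$ and $\Pi$ commute with $d^0$.

Let $(u_j,u_{j-1})$ satisfy the hypotheses of Definition~\ref{def:good}, and put $y=d^0u_j+pu_{j-1}$. Then $|\wt y|\le e^{-\mu(1+|w_1|^2)/2}$, and
\[
u_{j-1}=Qy-d^0Qu_j,\qquad d^0\Pi u_j=\Pi y.
\]
For each $|w_1|\le2$, apply Proposition~\ref{prop:flow} in the variables $w''$ to $e^{\mu|w_1|^2/2}\langle\Pi u_j,e_{w_1}\rangle$. Superposing the primitives, we get $v$ with $|\wt v|\le e^{-\mu|w|^2/2}$, such that the transform of $\Pi u_j-d^0v$ is $\le e^{-\mu/16}$ on the unit ball. After a cutoff, $(v,Qu_j)$ is a primitive of $(u_j,u_{j-1})$ with the same bounds.

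The maps and homotopies in \eqref{eq:cone} only cost $e^{o(\mu)}$. So the box is good, and this contradiction proves Theorem~\ref{th:box}.\qed

\section{Proof of Theorem \ref{th:main}}\label{sec:end}
We work at $0\in\CC^n$ and put $\beta=1/s$. Choose a finite filtered free resolution of $\cM$ whose graded complex is a resolution. Its transpose $(C,d)$ acts on test functions.

A class in $\mathcal Ext^j(\cM,\Db_X^*)_0$ is represented by a functional $f$ on test functions of degree $j$, with $f\circ d=0$ near $0$. After a dilation and a cutoff, we may assume that the resolution is defined for $|x_i|<10$, that $f$ is supported in $|x|\le5$, and that $f\circ d$ is supported in $|x|\ge4$.

There is an increasing function $\omega$, regularly varying of index $\beta$, such that $e^{-\omega}\wh f\in L^2$ and such that all the norms $\|g\|_A=\|e^{A\omega}\wh g\|_{L^2}$ are continuous on test functions. In the Beurling case take a large multiple of $t^\beta$. In the Roumieu case take $t^\beta$ times a slowly varying function tending to $0$ slowly enough. By the Hahn--Banach theorem, it is enough to prove that, for some $A$ and $C$,
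\begin{equation}\label{eq:goal}
\|d\varphi\|_A\le1\ \Longrightarrow\ |f(\varphi)|\le C
\end{equation}
for all test functions $\varphi$ supported in a fixed neighbourhood of $0$.

For $\lambda\in2^{\mathbf N}$, consider the box $\hbar_i=1/\lambda$ with strength $\mu_\lambda=20\,\omega(\lambda)$. Rescale the bases of $C$ by the powers of $\lambda$ given by the filtration. For unlimited $\lambda=\Lambda$, this only introduces moderate factors, and Lemma~\ref{lem:initial} applies. By Theorem~\ref{th:box}, all points are good for the zoom cover of radius $1/\log\lambda$. Put
\[
\phi_0(q,p)=|Rq|^2+\log(1+|Rp|^2)-1,\qquad\phi_1(q,p)=2^{-\beta}\phi_0(q,2p)+\tfrac14.
\]
These functions are strictly plurisubharmonic. Fix $m>0$ with $2^{-\beta}(m+\log4)+1/4<m$. Then $\phi_0\le\phi_1<m$ on $E=\{\phi_1\ge\phi_0\}$. Fix $R$ so large that $\Omega=\{\phi_0\le m+3\}$ lies in $|w|<1/2$.

Let $\varphi$ be supported in $|Rx|\le1/2$, and assume that $g=d\varphi$ satisfies $\|g\|_A\le1$. We construct vectors $\psi_\lambda$ in the range of $\chi_\Omega$ such that
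\begin{equation}\label{eq:psi}
|\wt\psi_\lambda|\le e^{-\mu_\lambda\phi_0},\qquad\|d\psi_\lambda-g\|\le e^{-(m+1)\mu_\lambda}.
\end{equation}
Here the coefficients of $d$ are cut off outside $|x|\le6$. On these vectors, this operator differs negligibly from $d_D$.

Both $\phi_0$ and $\phi_1$ are negative on $Z=\{p=0,\ |Rq|\le1/2\}$. Outside any neighbourhood of $Z$, the function $\wt\varphi$ is $O(e^{-N\omega(\lambda)})$ for all $N$. So $\psi_\lambda=\chi_\Omega\varphi$ satisfies \eqref{eq:psi} for large $\lambda$, depending on $\varphi$, and $f(\chi_\Omega\varphi)\to f(\varphi)$.

We now pass from $\lambda$ to $\lambda/2$, first for unlimited $\lambda$ and arbitrary internal $g$ and $\psi_\lambda$. The function $\wt g$ is negligible away from $|Rq|\le1/2$, and
\[
|\wt g|\le\exp\bigl(-(cA|p|^\beta-o(1))\mu_\lambda\bigr).
\]
For a large standard $A$, this and \eqref{eq:psi} give $|\wt{d\psi_\lambda}|\le e^{-\mu_\lambda(\phi_1+c)}$ on $E$. Proposition~\ref{prop:flow} then yields $\psi'=\psi_\lambda-dv$ with $|\wt\psi'|\le e^{-\mu_\lambda(\phi_1-o(1))}$.

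In the coordinates of the next box, this bound reads $|\wt\psi'|\le e^{-\mu_{\lambda/2}\phi_0-\mu_\lambda/5}$. Put $\psi_{\lambda/2}=\chi_\Omega\psi'$ in these coordinates. The discarded part and its differential have norm $\le e^{-(m+2)\mu_{\lambda/2}}$, so \eqref{eq:psi} persists.

For $|w|\le3$ we have $|f(e_w)|\le e^{7\omega(\lambda)}$. Moreover $f(dv)$ is negligible, because for $|w|\le1$ the function $e_w$ is $O(e^{-c\lambda})$ on a complex neighbourhood of the support of $f\circ d$. Therefore
\[
|f(\psi_\lambda)-f(\psi_{\lambda/2})|\le e^{-\mu_\lambda/2}.
\]

By overspill, this step is possible for all $\lambda$ larger than some standard $\lambda_0$ independent of $\varphi$. The series $\sum e^{-\mu_\lambda/2}$ converges. Finally, $\psi_{\lambda_0}$ is a superposition of the $e_w$, $w\in\Omega$, with coefficients bounded independently of $\varphi$, so $|f(\psi_{\lambda_0})|\le C$. This proves \eqref{eq:goal}, hence the vanishing. Injectivity follows from Baer's criterion, as $\cD_{X,x}$ is Noetherian.\qed

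\begin{thebibliography}{99}
\bibitem{BGR} S.~Bosch, U.~G\"untzer and R.~Remmert, \emph{Non-Archimedean analysis}, Springer, 1984.
\bibitem{Ehr} L.~Ehrenpreis, \emph{Fourier analysis in several complex variables}, Wiley, 1970.
\bibitem{Fef} C.~Fefferman, \emph{The uncertainty principle}, Bull. Amer. Math. Soc. \textbf{9} (1983), 129--206.
\bibitem{HS} N.~Honda and P.~Schapira, \emph{A vanishing theorem for holonomic modules with positive characteristic varieties}, Publ. RIMS \textbf{26} (1990), 529--534.
\bibitem{Kas} M.~Kashiwara, \emph{Regular holonomic $\cD$-modules and distributions on complex manifolds}, Adv. Stud. Pure Math. \textbf{8} (1987), 199--206.
\bibitem{KKO} M.~Kashiwara, T.~Kawai and T.~Oshima, \emph{Structure of cohomology groups whose coefficients are microfunction solution sheaves of systems of pseudo-differential equations with multiple characteristics I, II}, Proc. Japan Acad. \textbf{50} (1974).
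\bibitem{Kle} S.~Kleiman, \emph{The transversality of a general translate}, Compositio Math. \textbf{28} (1974), 287--297.
\bibitem{Kom} H.~Komatsu, \emph{Ultradistributions I}, J. Fac. Sci. Univ. Tokyo \textbf{20} (1973), 25--105.
\bibitem{LR} A.~H.~Lightstone and A.~Robinson, \emph{Nonarchimedean fields and asymptotic expansions}, North-Holland, 1975.
\bibitem{Mal} B.~Malgrange, \emph{Ideals of differentiable functions}, Oxford University Press, 1966.
\bibitem{Moc} T.~Mochizuki, \emph{The Stokes structure of a good meromorphic flat bundle}, J. Inst. Math. Jussieu \textbf{10} (2011), 675--712.
\bibitem{MFS} T.~Monteiro Fernandes and C.~Sabbah, \emph{The relative hermitian duality functor}, arXiv:2012.15171.
\bibitem{Pal} V.~P.~Palamodov, \emph{Linear differential operators with constant coefficients}, Springer, 1970.
\bibitem{Sab99} C.~Sabbah, \emph{Vanishing cycles and Hermitian duality}, arXiv:math/9910156.
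\bibitem{Sab00} C.~Sabbah, \emph{\'Equations diff\'erentielles \`a points singuliers irr\'eguliers et ph\'enom\`ene de Stokes en dimension 2}, Ast\'erisque \textbf{263} (2000).
\bibitem{Sab13} C.~Sabbah, \emph{Introduction to Stokes structures}, Lect. Notes in Math. 2060, Springer, 2013.
\bibitem{SKK} M.~Sato, T.~Kawai and M.~Kashiwara, \emph{Microfunctions and pseudo-differential equations}, Lect. Notes in Math. 287, Springer, 1973, 265--529.
\bibitem{Sch} P.~Schapira, \emph{Vanishing in highest degree for solutions of $D$-modules and perverse sheaves}, Publ. RIMS \textbf{26} (1990), 535--538.
\bibitem{Sjo} J.~Sj\"ostrand, \emph{Singularit\'es analytiques microlocales}, Ast\'erisque \textbf{95} (1982).
\bibitem{Wie} H.~Wielandt, \emph{\"Uber die Unbeschr\"anktheit der Operatoren der Quantenmechanik}, Math. Ann. \textbf{121} (1949), 21.
\end{thebibliography}
\end{document}
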